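\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title{From the Lagrange Triangle to the Figure Eight by Convexity:\\ A Short Proof of Marchal's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Marchal conjectured that the $P_{12}$ family of relative choreographies, which issues from Lagrange's equilateral solution of the equal mass three body problem, reaches the figure eight of Moore, Chenciner and Montgomery. Calleja, Garc\'ia-Azpeitia, H\'enot, Lessard and Mireles James proved this in 2024 using interval arithmetic. We give a short proof with no computer and no numerical estimates. A rearrangement shows that the symmetric action is, in effect, convex in the squared mutual distances. At each frequency its minimizer is therefore collision-free and unique up to signs, and these minimizers form the required analytic branch.
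\end{abstract}

\begin{center}
{\bf\small Key words:} {\small three body problem, figure eight choreography, $P_{12}$ family,\\ action minimization, rearrangement, Marchal's conjecture}
\end{center}

\section{Introduction}

Three equal masses can chase each other around a planar curve shaped like an eight. Moore found this motion numerically in 1993 \cite{Moore}, and Chenciner and Montgomery established its existence in 2000 by minimizing the action \cite{CM}. Marchal \cite{Marchal} noticed that the eight has the same twelve symmetries as a family of spatial orbits, periodic in a frame rotating with frequency $\Omega$, which he named $P_{12}$. The family can be approached in two ways.

\begin{itemize}
\item \textbf{By continuation:} it is the branch of symmetric orbits which leaves the plane of the Lagrange triangle at $\Omega=1$.
\item \textbf{By minimization:} its member at frequency $\Omega$ is sought as a minimizer of the action among symmetric loops.
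\end{itemize}

\emph{Marchal's conjecture} asserts that the branch continues to $\Omega=0$ and arrives there at the eight. It was proved in \cite{CGHLM} by validating, in interval arithmetic, a Fourier--Chebyshev approximation of the whole branch. Here we prove it by hand, by showing that the two approaches give the same orbits. The result is stated in full as Theorem~\ref{thm:main}. Informally, it reads as follows.

\begin{theorem}\label{thm:informal}
For each $\Omega\in[0,1]$, the action has only one minimizer with the symmetries of $P_{12}$, up to signs. These minimizers form an analytic branch of relative choreographies, which joins the Lagrange triangle to the figure eight of Chenciner and Montgomery.
\end{theorem}

The argument has four steps.

\begin{enumerate}
\item \textbf{Merging two loops:} any two symmetric loops can be replaced by a single one, so that the kinetic energies add and the squared mutual distances at least add.

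\item \textbf{Positivity and uniqueness:} merging a minimizer with a small loop shows that Newton's equation, with the mutual distances frozen, defines a nonnegative quadratic form. This excludes collisions. The kernel of the form has one horizontal and one vertical direction, which gives uniqueness.

\item \textbf{Desingularization:} after the vertical amplitude is factored out, the same positivity lets us apply the implicit function theorem at every $\Omega\in[0,1]$.

\item \textbf{The endpoint:} at $\Omega=0$ the description of the kernel forces the minimizer into a plane, where it solves the variational problem that defines the eight.
\end{enumerate}

Section~\ref{sec:setup} introduces the action and the quadratic form. Section~\ref{sec:branch} carries out the first three steps. Section~\ref{sec:proof} treats the endpoint, including the shape of the curve, and proves the main theorem. Section~\ref{sec:future} mentions some open problems. We use only textbook analysis, and none of the results recalled next.

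\subsection{Remarks on earlier work}

The variational route to the conjecture goes back to \cite{Marchal}. Chenciner \cite[\S4.2]{ChencinerICM} showed that the minimizers are collision-free, and that a vertical variation lowers the action of the Lagrange solution when $\Omega<1$. We reuse that variation. He left open whether the minimizer at $\Omega=0$ is planar, and whether the minimizers are unique and continuous in $\Omega$. Yu \cite{Yu21} proved planarity and raised the second question again. The local picture at the two ends was studied in \cite{CF08,CFM}.

The proof in \cite{CGHLM} does not involve minimization. We take from it our coordinates and the rescaling of the vertical component, a standard device at a simple bifurcation \cite{CR}. Recently Stavriianov \cite{Stav} proved that the planar minimizer of \cite{CM} is unique, by a computer-assisted calibration. That uniqueness also follows from Theorem~\ref{thm:informal}.

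Several other ideas below are borrowed. Lemma~\ref{lem:straight} is a variant of Yu's monotone rearrangement \cite{Yu17,Yu21}. Convexity of the potential in the squared distances was used in \cite{BT,CF09} to prove that relative equilibria minimize, and Lemma~\ref{lem:identity} is a version of that argument with non-constant distances. Gaining convexity by passing to squares is familiar from \cite{BBL}, and certifying a minimum by an extra coordinate is familiar from semidefinite programming \cite{BM}. The reflection argument and the torque formula in Lemma~\ref{lem:shape} come from \cite[Lemma 7]{CM}. To our knowledge, the merging lemma (Lemma~\ref{lem:merge}) and its use to control the whole family are new.

\section{Reformulation of the problem as a minimization}\label{sec:setup}

\subsection{Symmetry reduction}

With unit masses and unit gravitational constant, Newton's equations are
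\begin{equation}\label{eq:newton}
\ddot q_j=\sum_{l\ne j}\frac{q_l-q_j}{|q_l-q_j|^3},\qquad j=1,2,3.
\end{equation}
Write points of $\R^3=\C\times\R$ as $(\zeta,z)$ with $\zeta=x+iy$, and let $\bar J(\zeta,z)=(i\zeta,0)$. For $\Omega\in[0,1]$ we look for solutions
\begin{equation}\label{eq:ansatz}
q_j(t)=e^{-\Omega\bar Jt}\,U(t+4\pi j/3),\qquad j=1,2,3,
\end{equation}
where $U$ has period $2\pi$. Set
\[
\theta=2\pi/3,\qquad DU=\dot U-\Omega\bar JU,\qquad \delta U(t)=U(t+\theta)-U(t-\theta).
\]
Thus $|DU|$ is the inertial speed of one body, and $|\delta U|$ is the distance between the other two. We call $U$ \emph{collision-free} if $\delta U$ never vanishes. Equation \eqref{eq:newton} becomes
\begin{equation}\label{eq:delay}
D^2U=\delta\big(|\delta U|^{-3}\,\delta U\big).
\end{equation}

Integrals without limits are over one period. The loops with the symmetries of $P_{12}$ form the real Hilbert space $\cX=\cH\oplus\cV$, with horizontal and vertical parts
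\begin{align*}
\cH&=\Big\{\zeta\in H^1(\R/2\pi\Z,\C):\ \zeta(-t)=\overline{\zeta(t)},\ \ \zeta(t+\pi)=\zeta(t),\ \ \textstyle\int\zeta=0\Big\},\\
\cV&=\Big\{z\in H^1(\R/2\pi\Z,\R):\ z(-t)=z(t),\ \ z(t+\pi)=-z(t)\Big\}.
\end{align*}
The condition $\int\zeta=0$ follows from \eqref{eq:delay} when $\Omega\neq0$, and removes the translations when $\Omega=0$. For $E=(\zeta,z)\in\cX$ we have
\begin{gather}
\delta E(t)=-\delta E(t+\theta)-\delta E(t-\theta),\label{eq:triangle}\\
\delta\zeta(-t)=-\overline{\delta\zeta(t)},\qquad \delta z(-t)=-\delta z(t),\qquad \delta E(0)=\big(-2i\,y(\pi/3),\,0\big).\label{eq:sym}
\end{gather}
The functions $|\delta\zeta|$, $|\delta z|$, $|D\zeta|$ and $|\dot z|$ are even and $\pi$-periodic.

One third of the Lagrangian action is
\[
\cA_\Omega(E)=\frac12K(E)+\int\frac1{|\delta E|},\qquad\text{where } K(E)=\int|DE|^2 .
\]
The Fourier modes $k$ are even and nonzero in $\cH$, and odd in $\cV$. Since $|k-\Omega|\ge|k|/2$ for $|k|\ge2$, the form $K$ is equivalent to the squared $H^1$ norm, uniformly in $\Omega\in[0,1]$.

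\subsection{Freezing the distances}

Given a continuous, positive, even, $\pi$-periodic function $\rho$, define on $\cX$
\[
Q_\rho(E,E')=\int\langle DE,DE'\rangle-\int\rho\,\langle\delta E,\delta E'\rangle,\qquad Q_\rho(E)=Q_\rho(E,E),
\]
and let $N_\rho$ be the kernel of this bilinear form. The spaces $\cH$ and $\cV$ are $Q_\rho$-orthogonal, so both components of an element of $N_\rho$ lie in $N_\rho$. If $Q_\rho\ge0$, then $N_\rho=\{E:Q_\rho(E)=0\}$.

The operators $D$ and $\delta$ are skew-adjoint, and $D^2E-\delta(\rho\,\delta E)$ has the symmetries and the zero mean which define $\cX$. Hence $E\in N_\rho$ if and only if
\begin{equation}\label{eq:linear}
D^2E=\delta(\rho\,\delta E).
\end{equation}
This is a linear ordinary differential system for the triple $E(t),E(t\pm\theta)$. So $E$ is analytic whenever $\rho$ is.

For a collision-free $U\in\cX$, we write $Q_U$ and $N_U$ when $\rho=|\delta U|^{-3}$. The differential of $\cA_\Omega$ at $U$ is $Q_U(U,\cdot)$. Thus $U$ is a critical point exactly when $U\in N_U$, that is, when it solves \eqref{eq:delay}. In that case $U$ and $\rho$ are analytic.

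\begin{lemma}\label{lem:identity}
Let $U\in\cX$ be a collision-free solution of \eqref{eq:delay}, and let $E\in\cX$. With $r=|\delta U|$ and $s=|\delta E|$,
\[
\cA_\Omega(E)-\cA_\Omega(U)=\frac12Q_U(E)+\int\frac{(s-r)^2(s+2r)}{2r^3s}.
\]
\end{lemma}

\begin{proof}
From $Q_U(U)=0$ we get $\cA_\Omega(U)=\int\frac3{2r}$. The last integrand equals $\frac1s+\frac{s^2}{2r^3}-\frac3{2r}$.
\end{proof}

\subsection{The Lagrange triangle}

The rotating equilateral triangle is represented by the loop
\[
L_\Omega(t)=\big(3^{-1/6}(2-\Omega)^{-2/3}e^{2it},\,0\big).
\]

\begin{lemma}\label{lem:lagrange}
The loop $L_\Omega$ solves \eqref{eq:delay}. Moreover $Q_{L_\Omega}\ge0$ on $\cH$, and
\[
Q_{L_\Omega}(z)\ge\big(1-(2-\Omega)^2\big)\int z^2\qquad\text{for } z\in\cV,
\]
with equality for $z=\cos t$.
\end{lemma}

\begin{proof}
The operator $-\delta^2$ multiplies $e^{ikt}$ by $3$ if $3\nmid k$, and by $0$ otherwise. Here $\rho$ is the constant $(2-\Omega)^2/3$. The claims follow mode by mode, since $|k-\Omega|\ge2-\Omega$ in $\cH$ and $|k|\ge1$ in $\cV$.
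\end{proof}

\section{Existence of a branch of minimizers}\label{sec:branch}

\subsection{Rearrangement}

Suppose that two bodies coincide at time $0$. We show that all mutual distances can only grow if the bodies are made to move along the vertical axis with the same speeds.

\begin{lemma}\label{lem:straight}
Let $\eta\in\cH$ satisfy $\delta\eta(0)=0$, and let $z_1,z_2\in\cV$. Put $Y=(\eta,z_1,z_2)$ and $\sigma=(|D\eta|^2+\dot z_1^2+\dot z_2^2)^{1/2}$. Let $\hat z$ be the even $2\pi$-periodic function with
\[
\hat z(t)=\int_t^{\pi/2}\sigma\qquad\text{for }0\le t\le\pi .
\]
Then $\hat z\in\cV$, $K(\hat z)=\int\sigma^2$, and $|\delta Y|\le|\delta\hat z|$ everywhere.
\end{lemma}

\begin{proof}
Since $\sigma$ is even and $\pi$-periodic, $\hat z(\pi-t)=-\hat z(t)$. This gives the first two claims. By symmetry it suffices to prove the third on $[0,\pi/2]$. Put $\ell=-\delta\hat z$ and $w=(e^{-i\Omega t}\delta\eta,\delta z_1,\delta z_2)$. Then $|w|=|\delta Y|$ and $w(0)=0$.

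For $0\le t\le\pi/3$ we have
\begin{equation}\label{eq:speed}
\ell(t)=\int_{\theta-t}^{\theta+t}\sigma,\qquad |\dot w(t)|\le\sigma(\theta+t)+\sigma(\theta-t)=\dot\ell(t).
\end{equation}
Hence $|\delta Y|\le\ell$ on this interval.

For $\pi/3\le t\le\pi/2$, both $t-\pi/3$ and $\theta-t$ lie in $[0,\pi/3]$. So \eqref{eq:triangle} gives
\begin{equation}\label{eq:add}
|\delta Y(t)|\le|\delta Y(t-\tfrac\pi3)|+|\delta Y(\theta-t)|\le\ell(t-\tfrac\pi3)+\ell(\theta-t)=\ell(t).
\end{equation}
The last equality is \eqref{eq:triangle} for $\hat z$, because $\ell$ is odd and $\ell(t+\pi)=-\ell(t)$.
\end{proof}

The condition $\delta\eta(0)=0$ is a single real equation, so a linear combination of any two horizontal loops satisfies it. This is the key point of the paper.

\begin{lemma}\label{lem:merge}
For any $E_1,E_2\in\cX$ there is $E\in\cX$ with
\[
K(E)=K(E_1)+K(E_2)\qquad\text{and}\qquad|\delta E|^2\ge|\delta E_1|^2+|\delta E_2|^2\ \text{ everywhere.}
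\]
\end{lemma}

\begin{proof}
Write $E_k=(\zeta_k,z_k)$. For $\alpha\in\R$ set
\[
\zeta=\zeta_1\cos\alpha+\zeta_2\sin\alpha,\qquad\eta=-\zeta_1\sin\alpha+\zeta_2\cos\alpha .
\]
This rotation preserves both $|D\zeta_1|^2+|D\zeta_2|^2$ and $|\delta\zeta_1|^2+|\delta\zeta_2|^2$. By \eqref{eq:sym}, the numbers $\delta\zeta_1(0)$ and $\delta\zeta_2(0)$ are purely imaginary. We can therefore choose $\alpha$ with $\delta\eta(0)=0$. Take $E=(\zeta,\hat z)$, where $\hat z$ is given by Lemma~\ref{lem:straight}.
\end{proof}

\subsection{Positivity and uniqueness}

\begin{proposition}\label{prop:positive}
For each $\Omega\in[0,1]$, the action $\cA_\Omega$ attains its minimum on $\cX$. Every minimizer $U$ is a collision-free solution of \eqref{eq:delay}, and $Q_U\ge0$.
\end{proposition}

\begin{proof}
A minimizing sequence is bounded in $\cX$, so a subsequence converges weakly and uniformly. The limit is a minimizer, by the weak lower semicontinuity of $K$ and Fatou's lemma.

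Let $U$ be any minimizer. Its action is finite, so $\delta U\ne0$ almost everywhere. Given $E\in\cX$ and $\varepsilon>0$, merge $U$ with $\sqrt\varepsilon\,E$ by Lemma~\ref{lem:merge}. The resulting loop has action at least $\cA_\Omega(U)$, whence
\[
\int\frac1\varepsilon\left(\frac1{|\delta U|}-\frac1{\sqrt{|\delta U|^2+\varepsilon|\delta E|^2}}\right)\le\frac12K(E).
\]
Letting $\varepsilon\to0$, Fatou's lemma gives
\begin{equation}\label{eq:hardy}
\int\frac{|\delta E|^2}{|\delta U|^3}\le K(E)\qquad\text{for all }E\in\cX.
\end{equation}
The choice $E=(e^{2it},0)$ shows that $|\delta U|^{-3}$ is integrable. If $\delta U(t_0)=0$, then $|\delta U(t)|\le C|t-t_0|^{1/2}$ because $U\in H^1$, and this contradicts integrability. So $U$ is collision-free and solves \eqref{eq:delay}. Inequality \eqref{eq:hardy} says that $Q_U\ge0$.
\end{proof}

The equality case of Lemma~\ref{lem:straight} describes the kernel of $Q_U$.

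\begin{lemma}\label{lem:kernel}
Let $U$ be a minimizer.
\begin{enumerate}
\item[(i)] Every $v\in N_U\cap\cV$ is monotone on $[0,\pi/2]$. In particular $|v|\le|v(0)|$, and $\dim(N_U\cap\cV)\le1$.
\item[(ii)] If $\eta\in N_U\cap\cH$ and $\delta\eta(0)=0$, then $\eta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ stand for $v$ or for $\eta$. Apply Lemma~\ref{lem:straight} to $E$ alone, with the other two components zero. Then $0\le Q_U(\hat z)\le Q_U(E)=0$, which forces $|\delta E|=|\delta\hat z|$ everywhere.

(i) At $t=\theta$ this equality reads $|v(\theta)-v(0)|=\int_0^\theta|\dot v|$. So $v$ is monotone on $[0,\theta]$. The remaining claims follow because $v(\pi/2)=0$.

(ii) Suppose that $\eta\ne0$, and keep the notation $\ell$ and $w=e^{-i\Omega t}\delta\eta$. The analytic function $D\eta$ is not identically zero, so $\ell(\pi/6)>0$. By \eqref{eq:speed},
\[
|w(\pi/3)|=\ell(\pi/3)\ge\int_0^{\pi/3}|\dot w| .
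\]
Hence $w$ moves along a ray from the origin during $[0,\pi/3]$, and
\begin{equation}\label{eq:ray}
\delta\eta(\pi/3)=c\,e^{i\Omega\pi/6}\,\delta\eta(\pi/6)\ne0\qquad\text{for some }c>0 .
\end{equation}
The hypothesis and \eqref{eq:sym} show that $\eta(\pm\pi/3)$ is real. Therefore $\delta\eta(\pi/3)=\eta(0)-\eta(-\pi/3)$ is real.

On the other hand, \eqref{eq:triangle} and \eqref{eq:sym} give $\delta\eta(\pi/2)=-2i\operatorname{Im}\delta\eta(\pi/6)$. By the last equality in \eqref{eq:add}, this number has modulus $\ell(\pi/2)=2\ell(\pi/6)=2|\delta\eta(\pi/6)|$. So $\delta\eta(\pi/6)$ is purely imaginary. Now \eqref{eq:ray} requires $\cos(\Omega\pi/6)=0$, which is false.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $U=(\zeta,z)$ be a minimizer of $\cA_\Omega$. Then the minimizers are exactly the loops $(\pm\zeta,\pm z)$. If $\Omega=1$, they are $\pm L_1$. If $\Omega<1$, then $z(0)\ne0$.
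\end{proposition}

\begin{proof}
The four loops $(\pm\zeta,\pm z)$ have the same action. Let $E=(\eta,v)$ be any minimizer. Both terms on the right in Lemma~\ref{lem:identity} are nonnegative, so both vanish. Thus $E\in N_U$ and $|\delta E|=|\delta U|$. At $t=0$ this gives $\delta\eta(0)=\pm\delta\zeta(0)$, by \eqref{eq:sym}. Lemma~\ref{lem:kernel}(ii) then yields $\eta=\pm\zeta$. Equality of the actions leaves $K(v)=K(z)$, so $v=\pm z$ by Lemma~\ref{lem:kernel}(i).

If $\Omega=1$, then $Q_{L_1}\ge0$ by Lemma~\ref{lem:lagrange}, and $L_1$ is a minimizer by Lemma~\ref{lem:identity}.

Let $\Omega<1$, and suppose that $z(0)=0$. Then $z=0$ by Lemma~\ref{lem:kernel}(i), so $Q_{L_\Omega}(U)\ge0$. Since $\cA_\Omega(U)\le\cA_\Omega(L_\Omega)$, Lemma~\ref{lem:identity} based at $L_\Omega$ gives $|\delta U|=|\delta L_\Omega|$. But then $Q_U(\cos t)=Q_{L_\Omega}(\cos t)<0$, contrary to Proposition~\ref{prop:positive}.
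\end{proof}

A minimizer has no collision at $t=0$, so $y(\pi/3)\ne0$. We denote by $U_\Omega$ the only minimizer with $y(\pi/3)>0$ and $z(0)\ge0$. In particular $U_1=L_1$.

\subsection{Desingularization}

Write $U_\Omega=(\zeta,z)$. The space $N_{U_\Omega}\cap\cV$ contains exactly one function $u$ with $u(0)=1$. It is $z/z(0)$ if $\Omega<1$, and $\cos t$ if $\Omega=1$. Put $a=z(0)^2$ and $W=(\zeta,u)$. Then $U_\Omega=(\zeta,\sqrt a\,u)$, and $(a,W)\in\R\times\cX$ solves the desingularized system
\begin{equation}\label{eq:blowup}
D^2W=\delta(\rho\,\delta W),\qquad\rho=\big(|\delta\zeta|^2+a(\delta u)^2\big)^{-3/2},\qquad u(0)=1 .
\end{equation}
Below, a function on a closed interval is called analytic if it extends analytically to a neighborhood of that interval.

\begin{proposition}\label{prop:analytic}
The function $a$ is analytic on $[0,1]$, and $W$ is analytic in $(t,\Omega)\in\R/2\pi\Z\times[0,1]$. Near each point of this curve, \eqref{eq:blowup} has no other solution $(\Omega,a,W)$ with $\Omega\in[0,1]$.
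\end{proposition}

\begin{proof}
\emph{Continuity.} Let $\Omega_n\to\Omega$. Comparison with $L_1$ shows that the loops $U_{\Omega_n}$ are bounded in $\cX$. If a subsequence converges weakly, and hence uniformly, to $U$, then for every $E\in\cX$
\[
\cA_\Omega(U)\le\liminf\cA_{\Omega_n}(U_{\Omega_n})\le\lim\cA_{\Omega_n}(E)=\cA_\Omega(E).
\]
Also $U$ satisfies $y(\pi/3)\ge0$ and $z(0)\ge0$, so $U=U_\Omega$. Thus $a_n\to a$, while $\zeta_n\to\zeta$ and $\rho_n\to\rho$ uniformly.

By Lemma~\ref{lem:kernel}(i) we have $|u_n|\le1$, so $K(u_n)=\int\rho_n(\delta u_n)^2$ is bounded. Equation \eqref{eq:blowup} now bounds $W_n$ in $H^2$, which makes the sequence precompact in $\cX$. Every limit point of $u_n$ lies in $N_{U_\Omega}$ and equals $1$ at $t=0$, so it is $u$. Hence $W_n\to W$ in $\cX$.

\emph{Nondegeneracy.} System \eqref{eq:blowup} asks for the zeros of
\[
F(\Omega,a,W)=Q_\rho(W,\cdot)\in\cX^*
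\]
on the affine space $u(0)=1$. Since $H^1\subset C^0$, the map $F$ is analytic on the open set where $|\delta\zeta|^2+a(\delta u)^2$ is everywhere positive. Consider its derivative with respect to $(a,W)$ at a point of our curve. It sends $(b,E)$, where $E=(\eta,v)$ and $v(0)=0$, to
\begin{equation}\label{eq:derivative}
Q_\rho(E,\cdot)+\frac32\int\rho^{5/3}g\,\langle\delta W,\delta\,\cdot\,\rangle,\qquad g=2\langle\delta\zeta,\delta\eta\rangle+2a\,\delta u\,\delta v+b(\delta u)^2 .
\end{equation}
Identify $(b,E)$ with $E+(0,b\cos t)\in\cX$. Then this operator is a compact perturbation of the isomorphism $\cX\to\cX^*$ defined by $K$. So it is invertible provided that it is injective.

Suppose that the functional \eqref{eq:derivative} vanishes, and evaluate it on $E'=(2\eta,\,2av+bu)$. We have $\langle\delta W,\delta E'\rangle=g$ and $u\in N_\rho$, so
\[
2Q_\rho(\eta)+2a\,Q_\rho(v)+\frac32\int\rho^{5/3}g^2=0 .
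\]
All three terms are nonnegative. Hence $g=0$, and \eqref{eq:derivative} shows that $E\in N_\rho$. Lemma~\ref{lem:kernel}(i) gives $v=0$. Next, $0=g(0)=2\langle\delta\zeta(0),\delta\eta(0)\rangle$, where both entries are imaginary and the first is nonzero. So $\delta\eta(0)=0$, and $\eta=0$ by Lemma~\ref{lem:kernel}(ii). Finally $b(\delta u)^2=0$ gives $b=0$, because $\int\rho(\delta u)^2=K(u)>0$.

\emph{Analyticity.} By the analytic implicit function theorem, the zeros of $F$ near each point of our curve form an analytic graph over $\Omega$. By continuity, our curve coincides locally with this graph. Equation \eqref{eq:blowup} then makes $\Omega\mapsto W$ analytic with values in $H^2\subset C^1$. So the triple $W(t),W(t\pm\theta)$ solves an analytic ordinary differential system whose parameters and initial data are analytic in $\Omega$. It is therefore analytic in $(t,\Omega)$.
\end{proof}

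\section{Proof of Marchal's Conjecture}\label{sec:proof}

It remains to examine $U=U_0$. Put $P_0(t)=U(t)$ and $P_\pm(t)=U(t\pm\theta)$, and denote the sides of the triangle by
\[
r_0=|P_+-P_-|,\qquad r_\pm=|P_0-P_\mp| .
\]
Subtracting the center of mass from $U$ leaves $\delta U$ unchanged, and it lowers $K$ unless the center of mass is zero. Hence $P_0+P_++P_-=0$.

Let $\Lambda$ be the set of $H^1$ paths $(P_0,P_+,P_-)$ in the $yz$-plane, defined on $[0,\pi/6]$ and with zero center of mass, such that
\[
r_+=r_-\ \text{ at }t=0,\qquad P_-=0\ \text{ at }t=\pi/6 .
\]
These paths run from an isosceles configuration to an Euler configuration. Up to relabeling and reversal of time, a twelfth of the Chenciner--Montgomery eight of period $2\pi$ is by definition a minimizer of the action on $\Lambda$ \cite[\S3]{CM}.

\begin{lemma}\label{lem:planar}
The loop $U$ lies in the $yz$-plane. The minimizers of the action on $\Lambda$ are the path defined by $U$ and its images under linear isometries of the plane. In particular, $U$ is the eight of Chenciner and Montgomery.
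\end{lemma}

\begin{proof}
For $\Omega=0$ equation \eqref{eq:linear} has real coefficients, so $x=\operatorname{Re}\zeta$ belongs to $N_U\cap\cH$. Since $x$ is even, $\delta x(0)=0$. Lemma~\ref{lem:kernel}(ii) gives $x=0$. The symmetries give $U(\pm\pi/2)=0$ and $r_+(0)=r_-(0)$, so $U$ defines a path in $\Lambda$.

Conversely, take any path in $\Lambda$. At $t=0$ some linear reflection fixes $P_0$ and exchanges $P_\pm$. After a rotation, it is the reflection in the $z$-axis. Let $R(y,z)=(y,-z)$. The formulas
\[
E(t)=P_0(t),\qquad E(\tfrac\pi3-t)=-P_+(t),\qquad E(\tfrac\pi3+t)=RP_-(t),\qquad 0\le t\le\tfrac\pi6,
\]
define a continuous arc on $[0,\pi/2]$, from the $z$-axis to the origin. It extends by symmetry to a loop $E\in\cX$ which defines the given path, and $\cA_0(E)$ is four times the action of that path. Proposition~\ref{prop:unique} finishes the proof.
\end{proof}

The shape of the curve could now be quoted from \cite{CM}. We include a proof to keep the paper self-contained. Let $\mu=U\wedge\dot U=y\dot z-z\dot y$, which is the only nonzero component of $U\times\dot U$.

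\begin{lemma}\label{lem:shape}
The total angular momentum is zero, and $\mu<0$ on $(-\pi/2,\pi/2)$. The curve $U$ is an eight with two star-shaped lobes.
\end{lemma}

\begin{proof}
The function $\mu$ is even, and $\mu(t+\pi)=-\mu(t)$. The total angular momentum $\mu(t)+\mu(t+\theta)+\mu(t-\theta)$ is constant and changes sign after time $\pi$, so it is zero. Equivalently,
\begin{equation}\label{eq:mu}
\mu(t)=\mu(\tfrac\pi3-t)+\mu(\tfrac\pi3+t).
\end{equation}
The center of mass condition gives $z(0)=2z(\pi/3)$ and $\dot y(0)=-2\dot y(\pi/3)$. Thus $2\mu(\pi/3)=\mu(0)=4(z\dot y)(\pi/3)$. Since $y(\pi/3)>0$ and $z$ decreases on $[0,\pi/2]$, we obtain
\begin{equation}\label{eq:sign}
\mu(\pi/3)=\tfrac23\,(y\dot z)(\pi/3)\le0 .
\end{equation}

Let $\Delta=P_0\wedge P_+$, so that $\Delta(0)=z(0)\,y(\pi/3)>0$. We claim that
\begin{equation}\label{eq:generic}
\Delta\ne0,\qquad r_+\ne r_-,\qquad r_0\ne r_+\qquad\text{on }(0,\pi/6).
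\end{equation}
Suppose that one of these fails at $t_0$. We modify the path as follows.
\begin{itemize}
\item If $\Delta=0$, reflect it on $[t_0,\pi/6]$ in the line through the three bodies.
\item If $r_+=r_-$, reflect it on $[0,t_0]$ in the axis of the triangle, and exchange $P_+$ with $P_-$.
\item If $r_0=r_+$, reflect it on $[t_0,\pi/6]$ in the axis of the triangle, and exchange $P_0$ with $P_+$.
\end{itemize}
The new path lies in $\Lambda$ and has the same action, so it is analytic by Lemma~\ref{lem:planar}. It agrees with the old path on an interval, hence everywhere. The equality in question therefore holds on the modified interval, and then for all $t\in\R$. This is impossible, since $\Delta(0)>0$, $r_-=2r_+$ at $t=\pi/6$, and $r_0=2r_+$ at $t=\pi/2$. The claim follows, and with it $\Delta>0$ and $r_->r_+$ on $(0,\pi/6)$.

For $0<t<\pi/6$, Newton's equations for $P_0$ and $P_-$ give
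\[
\dot\mu(t)=(r_-^{-3}-r_+^{-3})\Delta<0,\qquad-\dot\mu(\tfrac\pi3+t)=(r_+^{-3}-r_0^{-3})\Delta\ne0 .
\]
By the second relation, $\mu$ is strictly monotone on $[\pi/3,\pi/2]$. Since $\mu(\pi/2)=0$, \eqref{eq:sign} gives $\mu(\pi/3)\le\mu<0$ on $[\pi/3,\pi/2)$. By the first relation, $\mu\le\mu(0)=2\mu(\pi/3)<0$ on $[0,\pi/6]$. Then \eqref{eq:mu} gives $\mu\le\mu(\pi/3)<0$ on $[\pi/6,\pi/3]$. As $\mu$ is even, it is negative on $(-\pi/2,\pi/2)$.

Finally, $z$ is analytic and monotone on $[0,\pi/2]$, with $z(0)>0=z(\pi/2)$. So $z>0$ on $(-\pi/2,\pi/2)$, and there $\frac{d}{dt}(y/z)=-\mu/z^2>0$. This arc thus leaves the origin, meets each ray of the half-plane $z>0$ at most once, and returns to the origin. The other half of the curve is its mirror image.
\end{proof}

We can now state Theorem~\ref{thm:informal} precisely.

\begin{theorem}\label{thm:main}
There are analytic functions $a:[0,1]\to\R$ and $(\zeta,u):\R/2\pi\Z\times[0,1]\to\C\times\R$, with $u(0,\Omega)=1$, $a>0$ on $[0,1)$ and $a(1)=0$, such that $U=(\zeta,\sqrt a\,u)$ has the following properties.
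\begin{enumerate}
\item[(a)] For every $\Omega\in[0,1]$, the loop $U(\cdot,\Omega)$ has the symmetries of $P_{12}$, and
\[
q_j(t)=e^{-\Omega\bar Jt}\,U(t+4\pi j/3,\Omega),\qquad j=1,2,3,
\]
is a collision-free solution of the three body problem \eqref{eq:newton}.

\item[(b)] The curve $(a,\zeta,u)$ is a locally unique branch of solutions of \eqref{eq:blowup}. Each $U(\cdot,\Omega)$ is the only minimizer of $\cA_\Omega$ on $\cX$, up to the signs of its horizontal and vertical parts.

\item[(c)] At $\Omega=1$ the solution is the Lagrange triangle, $U(t,1)=(3^{-1/6}e^{2it},0)$.

\item[(d)] At $\Omega=0$ the solution lies in the $yz$-plane, and it is the figure eight of Chenciner and Montgomery. Its center of mass and its angular momentum vanish. The curve $\hat q(t)=(z,y)(t+\pi/2)$ satisfies
\[
\hat q(t+\pi)=(-\hat q_1(t),\hat q_2(t)),\qquad\hat q(\pi-t)=(\hat q_1(t),-\hat q_2(t)).
\]
Moreover $U\times\dot U\ne0$ on $(-\pi/2,\pi/2)$, and the orbit is an eight with star-shaped lobes.
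\end{enumerate}
\end{theorem}

\begin{proof}
Take $U(\cdot,\Omega)=U_\Omega$. Analyticity and local uniqueness are Proposition~\ref{prop:analytic}. Part (a) follows from Proposition~\ref{prop:positive}. Proposition~\ref{prop:unique} gives the sign of $a$, the rest of (b), and (c). The symmetries of $\hat q$ restate those of $\cX$, and the rest of (d) is contained in Lemmas~\ref{lem:planar} and~\ref{lem:shape}.
\end{proof}

\begin{remark}
In \cite{CGHLM} the branch is constructed as the fixed point of a contraction. It is a continuous curve of solutions of \eqref{eq:blowup} starting at the Lagrange triangle. The set of $\Omega$ at which it agrees with our curve is closed, and is open by (b). So the two branches are the same.
\end{remark}

\begin{remark}
As in \cite{CGHLM}, the quantities which are analytic up to $\Omega=1$ are $a$, $\zeta$ and $u$. This is the best possible statement, because $a$ has a simple zero there. To see this, put $\varepsilon=1-\Omega$, $r=|\delta L_\Omega|$ and $s=|\delta U_\Omega|$. The functions $r$ and $s$ are bounded above and away from zero, uniformly in $\Omega$. Lemmas~\ref{lem:identity} and~\ref{lem:lagrange} give
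\[
r^{-3}\int(s-r)^2\le-Q_{L_\Omega}(U_\Omega)\le6\pi\varepsilon a .
\]
On the other hand,
\[
2\pi\varepsilon\le Q_{U_\Omega}(\cos t)-Q_{L_\Omega}(\cos t)\le C\|s-r\|_{L^2}.
\]
Hence $a\ge c\,\varepsilon$ for some $c>0$. Thus $U$ itself is analytic in $(t,\Omega)$ for $\Omega<1$, and analytic in $(t,\sqrt{1-\Omega})$ along the whole closed branch.
\end{remark}

\section{Future work}\label{sec:future}

The method gives no numerical enclosure of the orbits. For that purpose the computation in \cite{CGHLM} remains the reference, and Theorem~\ref{thm:main} shows that it encloses the global minimizers.

An analogue of Marchal's conjecture is expected for every odd number $n$ of bodies \cite{CF09,CGHLM}. Lemma~\ref{lem:identity} carries over, with one term for each mutual distance. The obstacle is Lemma~\ref{lem:merge}. At time $0$ there are $(n-1)/2$ symmetric pairs of bodies, and a rotation of two loops can in general make only one pair coincide. It would be interesting to know whether the inequality $Q_U\ge0$ holds nevertheless. One may also ask whether merging is possible in the less symmetric classes of \cite[\S4.2]{ChencinerICM}, where the question is whether a minimizer must acquire all the symmetries of the eight.

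\end{document}
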